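\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\uni}{\mathrm{Uni}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\spn}{\mathrm{sp}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

\title{Flexibility of phase diagrams of perturbed cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a cellular automaton on $\A^{\Z^d}$, and let $F_\epsilon$ be the process in which every iteration of $F$ is followed by independent uniform noise of rate $\epsilon$. For $d\geq22$, we determine which sets of positive rates occur as the set where $F_\epsilon$ has a unique invariant measure. They are the effective $G_\delta$ sets containing a neighborhood of $1$. The construction also gives probabilistic cellular automata with positive rates which have a unique invariant measure and are not ergodic.
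\end{abstract}

\maketitle

Perturb a cellular automaton $F$ by replacing, after every iteration and independently in every cell, the symbol by a uniform one with probability $\epsilon$. The resulting Markov process $F_\epsilon$ has at least one invariant measure, and the phase diagram of $F$ is the set
\[
\uni(F)=\{\epsilon\in[0,1]: F_\epsilon\text{ has exactly one invariant measure}\}.
\]
This set contains all rates close to $1$~\cite{MST19}. It misses all small rates for the automata of Toom~\cite{Toom80} and G\'acs~\cite{Gacs01}. Marsan, Sablik and T\"orm\"a~\cite{MST26} construct an automaton with at least two phase transitions. More recently, Douglas and Mghirbi~\cite{DM26}, building on their earlier classical constructions, obtain noisy local circuits whose ability to store information switches infinitely often, in an undecidable way, along a sequence of windows accumulating at $0$. The rates between these windows are not classified.

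Marsan and Sablik~\cite{MS25} ask which sets are of the form $\uni(F)$, and solve the problem for continuous maps of the Cantor set: one obtains the $G_\delta$ sets containing $1$. Their maps do not commute with the shift, and use larger and larger neighborhoods to estimate $\epsilon$. They leave open the case of cellular automata, where computability gives a further obstruction. We settle this case for positive noise and large dimension.

They also recall the question of whether a perturbed cellular automaton can have a unique invariant measure without being ergodic. The example of Chassaing and Mairesse~\cite{CM11} does not have positive rates, and that of Jahnel and K\"ulske~\cite{JK15} does not have finite range. Our automata answer this question positively.

As in~\cite{MS25,DM26}, the principle is to test the noise and to destroy a robust structure when the test fails. Here the structure is a tiling, protected by a vote in additional dimensions as in~\cite{GR88}. It encodes a number $\theta$ outside the prescribed set, and it survives only if $\epsilon=\theta$. After the obstructions (Section~\ref{sec:constraints}) and some estimates on errors (Section~\ref{sec:errors}), the construction is carried out in Section~\ref{sec:realization}. There are three difficulties.

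First, every invariant measure must be controlled, including patchworks of different tilings. We use a vote in which any two quorums still intersect once the influence of the noise is removed. This forces the patches to fit together. Second, $\epsilon$ must be measured exactly by a device which makes errors at a constant, unknown rate. We measure the correlation of an autonomous noisy signal at a large distance $m$. The errors of the device cannot increase this correlation, and in a healthy tiling they only cost a constant factor, so its exponential rate of decay can be tested exactly. Third, by compactness some limit tilings perform no test and never die. We confine them to a moving Sierpi\'nski carpet of density zero, so that no invariant measure sees them. They are responsible for the non-ergodicity proved in Section~\ref{sec:consequences}.

\begin{mainthm}
Let $d\geq22$ and $G\subset\,]0,1]$. The following are equivalent:
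\begin{enumerate}
\item there are a finite alphabet $\A$ and a cellular automaton $F$ on $\A^{\Z^d}$ such that $\uni(F)\setminus\{0\}=G$;
\item $G$ is an effective $G_\delta$ set which contains a neighborhood of $1$.
\end{enumerate}
In this case, for any rational $\eta\in\,]0,1[$ with $[1-\eta,1]\subset G$, one can choose $F$ such that $\uni(F)=G$ and $F_\epsilon$ is not ergodic for any $\epsilon\leq1-\eta$.
\end{mainthm}

\section{Definitions}

\subsection{Cellular automata and perturbations}

A cellular automaton is a map $F:\A^{\Z^d}\to\A^{\Z^d}$ of the form $F(x)_i=f(x_{i+\mathcal N})$, with $\A$ and $\mathcal N\subset\Z^d$ finite. In one step of $F_\epsilon$, one applies $F$, and then each cell independently receives a uniform symbol of $\A$ with probability $\epsilon$. The action of $F_\epsilon$ on probability measures is weakly continuous, so the accumulation points of the Ces\`aro means of $(F_\epsilon^t\mu)_t$ are invariant. We say that $F_\epsilon$ is \emph{ergodic} if $F_\epsilon^t\mu$ converges to the same limit for all $\mu$.

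\subsection{Effective sets}

A subset of $[0,1]$ is \emph{effectively open} if it is the trace of a computably enumerable union of open intervals with rational endpoints. In a space of sequences, one uses cylinders instead of intervals. The complements are \emph{effectively closed}. An \emph{effective $G_\delta$ set} is an intersection $\bigcap_kO_k$, where the $O_k$ are effectively open uniformly in $k$. We use the following simulation theorem, which refines a result of Hochman~\cite{Hoc09}.

\begin{thm}[\cite{AS13,DRS12}]\label{thm:simulation}
Let $\Omega$ be an effectively closed subshift on $\Z$. There are a nearest-neighbor subshift of finite type on $\Z^2$ and a letter-to-letter map which sends it onto the set of configurations whose rows are all equal to one element of $\Omega$. They can be computed from a description of $\Omega$.
\end{thm}

\subsection{Two inequalities}

By Harris' inequality~\cite{Har60}, two bounded nondecreasing functions of independent real variables have nonnegative covariance. By Hoeffding's inequality~\cite{Hoe63}, a sum of $H$ independent variables in $[-1,1]$ exceeds its mean by $Hx$ with probability at most $\exp(-Hx^2/2)$, and likewise from below.

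\section{Constraints for uniqueness}\label{sec:constraints}

The next statement gives the implication from (1) to (2). Its second part is an effective version of the topological constraint of~\cite{MS25}.

\begin{prop}\label{prop:constraints}
For every cellular automaton $F$, the set $\uni(F)$ contains a neighborhood of $1$ and is an effective $G_\delta$ set, uniformly in $F$.
\end{prop}

\begin{proof}
Two trajectories driven by the same noise disagree in a given cell at time $t$ with probability at most $((1-\epsilon)|\mathcal N|)^t$. This tends to $0$ when $\epsilon$ is close to $1$.

For a cylinder $C$ and $k\geq1$, consider the triples $(\epsilon,\mu,\nu)$ such that $\mu,\nu$ are $F_\epsilon$-invariant and $\mu(C)-\nu(C)\geq1/k$. Describe the measures by their values on cylinders. These triples then form a subset of $[0,1]^\N$ defined by a computable list of non-strict polynomial inequalities with rational coefficients. Its projection $K_{C,k}$ on the coordinate $\epsilon$ is compact. By compactness, a closed rational interval misses $K_{C,k}$ if and only if finitely many of the inequalities are incompatible over this interval, and this is semi-decidable. So the $K_{C,k}$ are uniformly effectively closed, and $\uni(F)$ is the complement of their union.
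\end{proof}

\section{Propagation of errors}\label{sec:errors}

A \emph{site} is an element of $\Z^{21}$, written
\[
(u,b,q,c,g)\in\Z^6\times\Z^2\times\Z\times\Z^2\times\Z^{10},\qquad g=(w,e,h,j,y)\in\Z^4\times\Z^6 .
\]
Only $u$ and $y$ play a role in this section. A \emph{point} is a site together with a time $t\in\Z$. All distances are for the supremum norm, and radii are integers. A \emph{ball} is a ball of points, and a \emph{disc} is a ball of sites taken at a single time. Let $R=1002$. The \emph{parents} of a point are the points at the previous time within distance $R$. A \emph{path} is a sequence of points, each followed by one of its parents.

Let $a_1,\dots,a_6$ be the canonical basis of $\Z^6$ and $a_0=-(a_1+\dots+a_6)$. A \emph{drift} is a vector $\xi\in\Z^6$ with $|\xi|\leq52$. For a point $p$ and a \emph{direction} $k\in\{0,\dots,6\}$, let $p[k]$ be the point at the previous time obtained by adding $1000a_k$ to $u$. Let $P_k(p)$ be the disc of radius $2$ around $p[k]$. Similarly, let $P_{k,\xi}(p)$ be the disc of radius $2$ around the point at the previous time obtained by adding $50a_k-\xi$ to $y$.

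\begin{defn}
For a set of points $N$, denote by $\cl N_\xi$ the smallest set which contains $N$, and which contains $p$ as soon as it meets two of the seven sets $P_k(p)$ or two of the seven sets $P_{k,\xi}(p)$. We write $\cl N=\cl N_0$, and call $N$ \emph{saturated} if $\cl N=N$.
\end{defn}

\subsection{Long paths}

The following lemma is a form of Toom's argument~\cite{Toom80}. The proof follows the method of~\cite{BS88,Gacs21}, with an additional pole which follows a given path.

\begin{lem}\label{lem:witness}
There is a constant $A$ with the following property. Call \emph{witness} for $N$ a finite nonempty set of points $\Gamma$, connected by steps of length at most $2R$, such that $|\Gamma\cap N|\geq|\Gamma|/A$. Then, for every $N$ and $\xi$, every finite path in $\cl N_\xi$ is contained in a witness for $N$.
\end{lem}

\begin{proof}
On $\Z^6$, let $\ell_0(y)=y_1+\dots+y_6$ and $\ell_i(y)=\ell_0(y)-7y_i$ for $1\leq i\leq6$. Then $\sum_i\ell_i=0$, $|\ell_i(y)|\leq11|y|$, and $\ell_i(a_k)=1$ for $k\neq i$. Put $\lambda_i(p)=\ell_i(u+y-t\xi)$ for $i\leq6$, and $\lambda_7=0$. Since $1000>11\cdot56$ and $50>11\cdot4$, we have $\lambda_i\geq\lambda_i(p)+1$ on $P_k(p)\cup P_{k,\xi}(p)$ for distinct $i,k\leq6$. A point enters $\cl N_\xi$ after finitely many applications of the rule. So the path lies in a finite set $E$ in which every $p\notin N$ has, for each $i\leq6$, a parent $p'\in E$ with $\lambda_i(p')\geq\lambda_i(p)+1$.

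Let $C$ bound $\sum_i|\lambda_i(p)-\lambda_i(p')|$ for all drifts and all $|p-p'|\leq2R$, and let $A=14C+8$. Join every point of $E$ to its parents in $E$, and let $E_t$ be the subgraph of the points of time at most $t$. Consider a component $Q$ of $E_t$, eight \emph{poles} $p_0,\dots,p_7\in Q$ of time $t$, and a path in $E$ starting at $p_7$. Put $\spn=\sum_i\lambda_i(p_i)$. We prove by induction on $t$ that there is a set $\Gamma\subset Q$, connected by steps of length at most $2R$ and containing the poles and the path, such that
\begin{equation}\label{eq:span}
|\Gamma|+2\,\spn\leq A|\Gamma\cap N|-2C .
\end{equation}
The lemma follows by placing all the poles at the first point of the path.

If $Q$ is a single point, it belongs to $N$ and $\spn=0$, so~\eqref{eq:span} holds. Otherwise every pole $p_i$ has a parent $p_i'\in E$. Choose it to increase $\lambda_i$ if $i\leq6$ and $p_i\notin N$, and choose $p_7'$ on the path if the path continues. The components of $E_{t-1}$ contained in $Q$ are linked together by \emph{forks}, that is, pairs of parents of one point. Take a minimal tree of components and forks containing all the $p_i'$. Let $Q_1,\dots,Q_l$ be its components. The $i$-th pole of $Q_s$ is $p_i'$ if $p_i'\in Q_s$, and otherwise the end in $Q_s$ of the fork leading towards $p_i'$. Let $\spn_s$ be the corresponding sum. Each fork provides exactly one pole of each index, and $\sum_i\lambda_i=0$, so
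\[
\sum_s\spn_s\geq\sum_i\lambda_i(p_i')-C(l-1).
\]
Apply the induction hypothesis in each $Q_s$, with the rest of the path or with a trivial path. Let $\Gamma$ consist of the resulting disjoint sets $\Gamma_s$ and the poles $p_i$. By minimality both ends of each fork are poles, so $\Gamma$ is connected. With $\Delta=\sum_i\lambda_i(p_i')-\spn$, we get
\[
|\Gamma|+2\,\spn\leq A\sum_s|\Gamma_s\cap N|-2C+8-2\Delta .
\]
If no $p_i$ is in $N$, then $\Delta\geq7$. Otherwise $\Delta\geq-7C$ and $|\Gamma\cap N|\geq\sum_s|\Gamma_s\cap N|+1$. Both cases give~\eqref{eq:span}.
\end{proof}

Suppose that $N$ is random, with $P(U\subset N)\leq\delta^{|U|}$ for all finite $U$. In a graph of degree $D$, a vertex belongs to at most $(3D)^L$ connected sets of size $L$. Therefore
\begin{equation}\label{eq:witness}
P(p\text{ belongs to a witness of size }L)\leq\gamma^L,\qquad\gamma=6(4R+1)^{22}\delta^{1/A}.
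\end{equation}

\subsection{Large errors}

\begin{lem}\label{lem:discs}
Let $D$ be saturated.
\begin{enumerate}
\item Suppose that, for two directions $k$, the set $D$ contains a disc of radius $\rho$ whose center has the same time as $p[k]$ and is within distance $1$ of it. Then $D$ contains the disc of radius $\rho+1$ around $p$.
\item If $D$ contains a disc of radius $\rho\geq R$, it contains the concentric disc of radius $\rho-R$ at the next time.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), for every $p'$ in the disc of radius $\rho+1$, the two given discs meet the corresponding sets $P_k(p')$. In (2), all the parents of the points considered are in $D$.
\end{proof}

\begin{lem}\label{lem:balls}
There is $\delta_0>0$ with the following property. Consider three random families of balls, possibly dependent. Suppose that each of them contains any given pairwise disjoint balls, of radii $\rho_1,\dots,\rho_l$, with probability at most $\delta_0^{\sum(\rho_s+1)}$. If $N$ is the union of all the balls of the three families, then $P(p\in\cl N)\leq\frac12$ for every $p$.
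\end{lem}

\begin{proof}
The union of the three families satisfies the same hypothesis with $\delta_1=3\delta_0^{1/3}$, since one family carries at least a third of $\sum(\rho_s+1)$. By monotone convergence, we may keep only the balls inside a fixed finite box. By Vitali's covering lemma, select disjoint balls which cover all the others once their radii are tripled.

By Lemma~\ref{lem:discs}(1), the disc of radius $\rho$ around a point is generated by $\rho+1$ points: go back $\rho$ steps in time and add $1000(sa_1+(\rho-s)a_2)$ to $u$, for $0\leq s\leq\rho$. Together with Lemma~\ref{lem:discs}(2), this gives a constant $C$ such that the triple of a ball $B$ of radius $\rho$ lies in $\cl{J(B)}$. Here $J(B)$ has at most $C(\rho+1)$ points, all within distance $C(\rho+1)$ of the center. Let $N'$ be the union of the $J(B)$ over the selected balls, so that $\cl N\subset\cl{N'}$. If $U\subset N'$, the selected balls with $J(B)\cap U\neq\emptyset$ satisfy $\sum(\rho+1)\geq|U|/C$. Summing over the possible families gives, for $\delta_1$ small,
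\[
P(U\subset N')\leq\delta_1^{|U|/2C}\prod_{B:\,J(B)\cap U\neq\emptyset}\left(1+\delta_1^{(\rho(B)+1)/2}\right)\leq\left(2\delta_1^{1/2C}\right)^{|U|}.
\]
We conclude by Lemma~\ref{lem:witness} and~\eqref{eq:witness}.
\end{proof}

From now on, $\delta\leq\delta_0$ is a fixed positive rational, small enough that the constant $\gamma$ of~\eqref{eq:witness} satisfies
\begin{equation}\label{eq:delta}
\sum_{L\geq1}(2\cdot10^5L+1)^{22}\gamma^L\leq\frac1{100}\qquad\text{and}\qquad\gamma\leq\delta_0^{4\cdot10^6}.
\end{equation}

\section{Realization}\label{sec:realization}

Fix an effective $G_\delta$ set $G=\bigcap_kO_k\subset\,]0,1]$ and a rational $\eta\in\,]0,1[$ with $[1-\eta,1]\subset G$. The sets
\[
K_\kappa=\left[\tfrac1{\kappa+1},1-\eta\right]\setminus(O_0\cap\dots\cap O_\kappa),\qquad\kappa\in\N,
\]
are uniformly effectively closed and increase to $]0,1]\setminus G$.

\subsection{Layers and faults}

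We describe a rule on $\Z^{21}$ with several tracks, each subject to its own independent noise of rate $\epsilon$. This reduces to the usual noise in dimension $22$. Take one copy of the rule for each $z\in\Z$, and store track number $l$ of copy $z$ in the hyperplane whose last coordinate is $z+l$. The tracks of one copy then lie in different cells. If $d>22$, the remaining coordinates index further copies.

The automaton $F$ is this rule composed with the shift by $(1,1)$ in the coordinate $c$. We always reason on one copy, and in the moving frame where this shift disappears. In this frame the noise is still independent, and a fixed cell of $F$ sees its coordinate $c$ increase by $(1,1)$ at each step.

Four layers are \emph{protected}. The layer of \emph{labels} takes its values in $\Sigma\cup\{\bot\}$, for a finite set $\Sigma$ defined below. The layer $W$ takes its values in $\{-1,0,1,\bot\}$, and the layers $X^1,X^2$ in $\{-1,0,1\}$. The \emph{blank} value is $\bot$ for the first two and $0$ for the others.

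A protected layer is written identically on $r_0$ tracks, whose alphabets are enlarged by many junk symbols that the rule never writes. Its value is read on the first track without junk. If there is none, the value is blank and we speak of an \emph{erasure}. If this first track has just been written by the noise, the value is uniform and we speak of a \emph{fake}. Otherwise the value is the one computed by the rule. Erasures and fakes are called \emph{faults}. They are independent from point to point and do not depend on the configuration. Choose $r_0$ with $(1-\eta)^{r_0}\leq\delta/8$, and make the proportion of symbols which are not junk at most $\delta/(8r_0)$. Then:
\begin{itemize}
\item for every $\epsilon$, a point carries a fake with probability at most $\delta$;
\item for $\epsilon\leq1-\eta$, a point carries a fault with probability at most $\delta$.
\end{itemize}

\subsection{The measuring layers}

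A \emph{slice} is a set of points on which $(u,b,q,c,w+t)$ is fixed. Let $p^-$ be obtained from $p$ by decreasing $t$ and increasing $w$ by $1$. It lies in the slice of $p$.

There are two unprotected layers $Z^1,Z^2$ with values in $\{-1,0,1\}$, and $J=\lceil1/\eta\rceil$ unprotected control bits, which the rule sets to $0$. The rule copies $Z^1(p)$ from the point obtained from $p^-$ by decreasing $e$ by $1$. It does the same for $Z^2$ if all the control bits at $p^-$ equal $1$, and writes $0$ otherwise. Thus $Z^i$ travels along independent \emph{lines}. At each step its value is kept with probability $s_i(\epsilon)$, where
\[
s_1(\epsilon)=1-\epsilon,\qquad s_2(\epsilon)=(1-\epsilon)(\epsilon/2)^J .
\]
Otherwise it is \emph{reset} to an independent sample of a symmetric law, which is also the stationary law. For $\epsilon>0$, this law gives mass at least $2\epsilon/3$ to $\{-1,1\}$. Since $s_1$ decreases on $[0,1]$ and $s_2$ increases on $[0,1-\eta]$,
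\begin{equation}\label{eq:separate}
\text{if }\theta\in\,]0,1-\eta]\text{ and }\epsilon\neq\theta,\text{ then }s_i(\epsilon)<s_i(\theta)\text{ for some }i .
\end{equation}

The layers $X^1,X^2,W$ obey an \emph{instruction}, which is part of the label computed by the rule at $p$, before the noise. If this label is $\bot$, the rule makes them blank. There are finitely many instructions, and each consists of the following data.
\begin{itemize}
\item For $X^i$, an odd nondecreasing function of $Z^i(p^-)$ and of the values of $X^i$ at the points obtained from $p^-$ by changing $j$ by at most $1$ and $y$ by at most $102$.
\item For $W$, a function $f$ with values in $\{-1,0,1\}$. Its arguments are either one value $X^i(p^-)$, or some of the values of $W$ at the points obtained from $p^-$ by changing $(e,h)$ by at most $1$. Direction $k$ \emph{proposes} $a$ if, for every translation of the arguments in $y$ by a vector of $50a_k+\{-1,0,1\}^6$, no argument is $\bot$ and $f$ returns $a$. The rule writes $a$ if at least six directions propose $a$, and $\bot$ otherwise.
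\end{itemize}
In the \emph{idle} instruction all these functions are constant equal to $0$. A \emph{channel} is the part of a slice where $(e,h)$ is fixed. Whatever the labels, $X^i$ only reads $X^i$ and $Z^i$, and only in its own channel.

\subsection{Addresses and labels}

Let $\Z_5$ be the ring of $5$-adic integers. The \emph{carpet} $C_l\subset\Z_5^2$ is the set of pairs such that, at each of the first $l$ positions, at least one of the two digits is $0$ or $4$. The \emph{pattern of order $l$} is $C_l\cap\{0,\dots,5^l-1\}^2$. By induction on $l$, it is connected and contains the boundary of this square. It meets each line of direction $(1,1)$ in at most $4^l$ points. Indeed, on such a line, once the lower digits are known, the next two digits differ by a known amount modulo $5$, which leaves at most four choices.

An \emph{address} is a tuple
\[
\alpha=(\theta,\kappa,\mathbf c,\mathbf g)\in\{0,1\}^\N\times(\N\cup\{\infty\})\times\Z_5^2\times\Z_5^{10}.
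\]
We also write $\theta$ for the number of $[0,1]$ with this binary expansion, and $\theta_m$ for its truncation to $m$ digits. We call $\kappa$ the \emph{depth}, and put $l(\kappa)=\lfloor\log_5(\kappa+1)\rfloor$ and $l(\infty)=\infty$. Writing $\kappa$ in unary, we view addresses as sequences over a finite alphabet $B$.

A \emph{move} changes one coordinate of $c$ or $g$ by $\pm1$, or increases $q$ by $1$. Moves act on sites. They also act computably on addresses, through $\mathbf c$, $\mathbf g$ and $\kappa$ respectively. A \emph{flag} consists of a set of \emph{required} moves, an instruction, and a bit telling whether it is a \emph{check}. Put $\kappa_m=6^{m^3}$ for $m\geq m_0$, where $m_0$ is a large absolute constant. A pair of an address and a flag is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] For every integer $l\leq l(\kappa)$, we have $\mathbf c\in C_l$. Every move of $\mathbf c$ which stays in $C_l$ and changes only the first $l$ digits is required.
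\item[(A2)] If $\kappa$ is finite, then $\theta\in K_\kappa$. A move is required if and only if the resulting address $(\theta,\kappa',\mathbf c',\mathbf g')$ satisfies $\mathbf c'\in C_{l(\kappa')}$. In particular, all the moves of $g$ are required.
\item[(A3)] If $\kappa=\kappa_m$, the instruction is the one assigned to $\mathbf g$ modulo $5^{m^3}$ by the test of level $m$ with parameter $\theta_m$ (Section~\ref{sec:test}). At the other finite depths it is idle.
\item[(A4)] If $\kappa$ is finite, the flag is a check if and only if, for some $m$, we have $\kappa=\kappa_m-1$ and $\mathbf g\equiv0$ modulo $5^{m^3}$, and the move of $q$ is required.
\end{enumerate}
The admissible pairs form an effectively closed set.

We store addresses in the planes of the coordinate $b$ by a Toeplitz coding, in the spirit of~\cite{BaS19}. Let $\Omega_0$ be the set of $\omega\in(\{0,1\}\times B)^\Z$ for which there are a $2$-adic integer $z$ and $\alpha\in B^\N$ such that $\omega_i=(\nu\bmod2,\alpha_\nu)$ whenever $i-z$ has finite valuation $\nu$. The first component determines $z$ digit by digit from finite windows. So $\Omega_0$ is an effectively closed subshift, and $\dec:\omega\mapsto\alpha$ is computable, onto and shift-invariant.

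Let $\Omega$ be the subshift with a constant flag, a main track $\omega\in\Omega_0$, and one track $\omega^\zeta\in\Omega_0$ for each move $\zeta$, subject to two conditions: $\dec(\omega)$ and the flag are admissible, and $\dec(\omega^\zeta)=\dec(\omega)+\zeta$. It is effectively closed. Let $\Theta\subset\Sigma^{\Z^2}$ be given by Theorem~\ref{thm:simulation}. Each $\sigma\in\Sigma$ has a flag and one symbol on each track.

\begin{defn}
A label $\sigma\in\Sigma$ is \emph{supported} at a point if, at the time of this point:
\begin{itemize}
\item all the sites obtained by changing $u$ by at most $1$ carry $\sigma$;
\item the four neighbors in the coordinate $b$ carry labels that $\Theta$ allows next to $\sigma$;
\item for each move $\zeta$ required by $\sigma$, the site moved by $\zeta$ carries a label whose main symbol is the symbol of $\sigma$ on track $\zeta$;
\item if $\sigma$ is a check, then $W=1$ at the site obtained by increasing $q$ by $1$.
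\end{itemize}
The label computed at $p$ is $\sigma$ if $\sigma$ is supported at $p[k]$ for at least five directions $k$, and $\bot$ if there is no such $\sigma$.
\end{defn}

Information only travels towards smaller $q$. More precisely:
\begin{equation}\label{eq:oneway}
\begin{gathered}
\text{the labels in the hyperplane $q$ are not influenced}\\
\text{by the measuring layers of the hyperplanes $q'\leq q$.}
\end{gathered}
\end{equation}

\subsection{The test of level $m$}\label{sec:test}

The test uses $i=1$ if $m$ is odd and $i=2$ if $m$ is even. We write $X,Z,s$ for $X^i,Z^i,s_i$, and put
\[
H=2^{m^2},\qquad n=2^{m^3},\qquad r=3^{m^3}.
\]
In a slice, $w$ decreases by $1$ at each step. So assigning instructions to the values of $g$ amounts to giving a program, which tells each position $(e,h,j,y)$ what to do at each step. Our program ends at $w=0$, is repeated with period $5^{m^3}$ in every coordinate of $g$, and is idle where nothing is specified.

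Inside a channel, a \emph{register} of radius $\rho$ is a set of points with fixed $j$ and $t$, and with $|y|\leq\rho$. A \emph{vote of drift $\xi$} sets $X$ to the median of its seven values at $y+50a_k-\xi$, taken at the same or an adjacent position $j$. Votes of drift $0$, performed for all $|y|\leq n$, keep a register in place, move it or duplicate it along $j$. The median of three such votes \emph{merges} three adjacent registers.

A \emph{regrowth} starts from a point with $y=0$, its \emph{seed}, and lasts $n$ steps. At step $\tau$ it acts on the points with the same $j$ and with $|y|\leq\tau$, which form its \emph{cone}. If $\tau\leq10^5$, such a point copies a neighbor of norm at most $\tau-1$. Otherwise it votes with the drift obtained by rounding $52y/\tau$. Its seven voters then have norm at most $\tau-52+\frac12+50\leq\tau-1$, so they are in the cone.

A regrowth fails with constant probability, and may then leave a register whose parts disagree. The following recursion, a form of Byzantine agreement~\cite{PSL80}, removes such disagreements. The gadget $\mathsf G_0$ is a regrowth from the center of the incoming register. The gadget $\mathsf G_{l+1}$ consists of two successive \emph{rounds}. A round sends three copies of the register to positions $3^lm^5$ apart, applies $\mathsf G_l$ to each, brings them back and merges them.

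The program uses the $2H$ channels with $e\in\{0,m\}$ and $h\in\{m^5,2m^5,\dots,Hm^5\}$. It has four phases.
\begin{enumerate}
\item It stays idle for $n$ steps.
\item In each of these channels, the point $j=0$, $y=0$ copies $Z$ into $X$. This \emph{first seed} is followed by a regrowth and then by $\mathsf G_m$. The channels $e=m$ start $m$ steps later than the channels $e=0$, which wait for them at the end. Thus the two first seeds with the same $h$ read the same line of $Z$.
\item For $\tau_1$ steps, in each of these channels and for $j=0$, $|y|\leq n$, the function $f$ is the identity. Its argument is $X(p^-)$ at the first step and $W(p^-)$ afterwards.
\item For $\tau_2$ steps, the layer $W$ evaluates a circuit in the plane $(e,h)$, with the same instructions for all $|y|\leq n$. From inputs $v_h$ at $(0,h)$ and $v_h'$ at $(m,h)$, it returns $1$ at $e=h=0$ if
\begin{equation}\label{eq:threshold}
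\sum_hv_hv_h'\geq\frac Hm\,s(\theta_m)^m,
\end{equation}
and $0$ otherwise.
\end{enumerate}
A planar array with freely prescribed gates evaluates a Boolean circuit in polynomial space and time. So we can take $m^4\leq\tau_2\leq2^{O(m^2)}$, independent of $\theta$, and we put $\tau_1=51\tau_2$. The program is computable from $m$ and $\theta_m$. For $m\geq m_0$, its duration and width are less than $r/(2R)$.

The answer appears at an \emph{output point} $o$, where $\mathbf g\equiv0$. The \emph{run} of $o$ is the set of points of its slice which are within distance $r$ of $o$ and not later than $o$.

\subsection{Analysis of a test}

The definitions below only use the geometry of the program. They make sense for any point $o$, whatever the labels around it. We assume $\epsilon>0$.

We first attach a value to each of the $2H$ channels. For $a\in\{-1,0,1\}$, let $V_a^0$ be the set of $y$ where $X=a$ at $j=0$ at the end of phase 2. Define
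\[
V_a^{\tau+1}=\{y:\ y+50a_k+\{-1,0,1\}^6\subset V_a^\tau\text{ for at least five }k\}.
\]
Two sets of five directions intersect. By induction, $V_a^\tau$ and $V_{a'}^\tau$ are therefore at distance greater than $2\tau$ for $a\neq a'$. So at most one $V_a^{\tau_1}$ meets $\{|y|\leq\tau_1\}$. The \emph{value} of the channel is this $a$, or $0$ if there is none. It is an odd nondecreasing function of $X$.

The \emph{restarted process} is obtained by setting $X$ to $0$ and $Z$ to fresh independent stationary samples at the beginning of phase 1, and then using the same labels and noise. Let $\tilde v_h,\tilde v_h'$ be the values of the channels $(0,h)$ and $(m,h)$ in this process, and
\[
T(o)=\sum_h\tilde v_h\tilde v_h'.
\]
The \emph{private noise} of $o$ consists of the fresh samples, the noise of $Z$ and of the control bits, and the values of the fakes of $X$. It is taken in the slice of $o$, within distance $2r$ of $o$, and during the program. We say that $o$ is \emph{refreshed} if every line which meets the run during the program is reset in the first $n/4$ steps. This depends only on the private noise, and
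\begin{equation}\label{eq:refresh}
P(o\text{ is not refreshed})\leq(2r+1)^{22}s(\epsilon)^{n/4}.
\end{equation}

The first lemma says that missing labels can suppress the answer but cannot falsify it.

\begin{lem}\label{lem:answer}
Let $D$ be a saturated set with no path of $n/2$ points inside the run. Suppose that every point of the run outside $D$ carries no fake, and that its computed label is $\bot$ or bears the instruction of the program. If $o\notin D$ is refreshed and $W(o)\neq\bot$, then $W(o)=1$ if and only if $T(o)\geq Hs(\theta_m)^m/m$.
\end{lem}

\begin{proof}
At a point outside $D$ where $W=a\neq\bot$, at least five directions propose $a$ using only points outside $D$. By induction, such a point at step $\tau$ of phase 3 belongs to $V_a^\tau$. At the end of phase 3, if $|y|\leq\tau_1$, it thus carries the value of its channel. The same induction in phase 4 shows that $W(o)$ is the answer of the circuit on the values of the channels.

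These values are the same in the restarted process. Indeed, after $n/4$ steps the two processes have the same $Z$ in the run, and in phase 1 both have $X=0$ outside $D$. A disagreement on $X$ at the end of phase 1, at a point which matters for the values, would be traced back along a path of $n/2$ points of $D$.
\end{proof}

\begin{lem}\label{lem:correlation}
Let $\E$ be a $\sigma$-algebra which is independent of the private noise of $o$, and which determines the computed labels and the positions and types of the faults in the run. Given $\E$, the products $\tilde v_h\tilde v_h'$ are independent and their expectations lie in $[0,s(\epsilon)^m]$. On an event of $\E$ on which $\tilde v_h$ and $\tilde v_h'$ are the values of $Z$ read by the two first seeds, the expectation is at least $\frac23\epsilon\,s(\epsilon)^m$.
\end{lem}

\begin{proof}
We condition on $\E$. Different values of $h$ use disjoint parts of the private noise, which gives the independence.

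Average $\tilde v_h$ and $\tilde v_h'$ over the values of the fakes in their respective channels. We obtain odd, hence centered, functions $\phi(U)$ and $\phi'(U')$ bounded by $1$, where $U_l$ and $U_l'$ are the values of line $l$ at $e=0$ and $e=m$. The pairs $(U_l,U_l')$ are independent. Moreover $U_l'$ is a copy of $U_l$ with probability $s(\epsilon)^m$, and an independent sample otherwise. In a product orthonormal basis containing the constant function, conditional expectation given $U$ therefore multiplies each nonconstant element by a positive power of $s(\epsilon)^m$. The upper bound follows from the Cauchy--Schwarz inequality.

Now condition on all the private noise except the signs of the values it writes. These signs are independent and fair, and $\tilde v_h,\tilde v_h'$ are odd nondecreasing functions of them. By Harris' inequality, the conditional expectation of the product is nonnegative. In the last case of the statement, it equals $1$ whenever the line read by the first seeds is nonzero at $e=0$ and is not reset up to $e=m$. This has probability at least $\frac23\epsilon\,s(\epsilon)^m$.
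\end{proof}

It remains to see when the program works. Let $N$ be a set containing the faults of the run. A seed is \emph{calm} if, for all $L<m^4$, no witness for $N$ of size $L$ comes within distance $10^5L$ of it. A gadget $\mathsf G_0$ is \emph{sound} if its seed is calm. A gadget $\mathsf G_{l+1}$ is sound if at least five of its six gadgets $\mathsf G_l$ are. The run is \emph{good} for $N$ if:
\begin{enumerate}
\item[(G1)] outside $\bigcap_\xi\cl N_\xi$, its computed labels bear the instructions of the program;
\item[(G2)] it meets no witness of size at least $m^4$;
\item[(G3)] its $2H$ gadgets $\mathsf G_m$ are sound, and both first seeds are calm for at least $H/2$ values of $h$.
\end{enumerate}

\begin{lem}\label{lem:good}
In a good run, the value of a channel whose first seed is calm is the value of $Z$ read by this seed. This also holds in the restarted process. Moreover, $W(o)\neq\bot$ if $o\notin\cl N$.
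\end{lem}

\begin{proof}
Say that a register \emph{holds} $a$ if $X=a$ at all its points outside $\cl N$. A point outside $\cl N$ follows the program, and in a vote of drift $0$ six of its seven voters are outside $\cl N$. So these votes transmit the value held, at the cost of $50$ units of radius per step. A merge holds $a$ if two of the three registers do, and it holds some value if each of the three does.

We claim that a regrowth from a calm seed where $X=a$ ends with a register of radius $\lfloor n/110\rfloor$ which holds $a$. Put $D=\bigcap_\xi\cl N_\xi$ and $\rho(\tau)=\lceil\tau/10^5\rceil$. By calmness, (G2) and Lemma~\ref{lem:witness}, no path of $\rho(\tau)$ points in any $\cl N_\xi$ starts at step $\tau$ of the cone. Call a point of the cone \emph{wrong} if $X\neq a$. Up to step $10^5$ the cone avoids $D$, so it contains no wrong point. Afterwards, a wrong point is in $D$ or has at least four wrong voters. A \emph{chain} is a path of wrong points in which each point but the last is outside $D$ and is followed by one of its voters.

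Let $p$ be wrong at step $\tau$, with drift $\xi$. We show by induction on $\tau$ that the chains from $p$ lie in $\cl N_\xi$ and have fewer than $\rho(\tau)$ points. By the induction hypothesis they have at most $\rho(\tau)\leq2\tau/10^5$ points. Along them, $52y/\tau$ varies by at most $52\cdot103\cdot4/10^5<\frac12$, so the drift stays within distance $1$ of $\xi$. Hence the $k$-th voter of each of their points $p'$ lies in $P_{k,\xi}(p')$. Maximal chains end in $D$, so by going forward in time we see that all these chains lie in $\cl N_\xi$. They therefore have fewer than $\rho(\tau)$ points. At step $n$ the drift vanishes for $|y|\leq n/110$, which proves the claim.

Each register is used within $2^{O(m^2)}$ steps after its regrowth, so all radii stay above $n/200$. A calm seed is outside $\cl N$, so it carries the value held by the incoming register, if there is one. We deduce by induction that a sound gadget produces a register which holds some value, and that it preserves a value already held. Indeed, a round with at most one unsound gadget preserves a held value, a round with none always produces one, and one of the two rounds has none.

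Thus, at the end of phase 2, the register of each channel holds a value $a$. This is the value read from $Z$ if the first seed is calm. By induction, at step $\tau$ of phase 3, the points outside $\cl N$ with $|y|\leq52\tau_1-51\tau$ belong to $V_a^\tau$ and have $W=a$. At step $\tau_1$ there is such a point, since otherwise saturation would give a path of $\tau_2\geq m^4$ points in $\cl N$, contradicting (G2). So $a$ is the value of the channel. Continuing the induction through phase 4 gives $W(o)\neq\bot$ if $o\notin\cl N$. The argument does not depend on the initial values of $X$ and $Z$, so it applies to the restarted process.
\end{proof}

\subsection{Uniqueness on $G$}

\begin{prop}\label{prop:unique}
If $\epsilon\in G$, then $F_\epsilon$ has a unique invariant measure.
\end{prop}

\begin{proof}
Consider a stationary trajectory indexed by $t\in\Z$, together with its noise. Let $N$ be the set of fakes and $D=\cl N$. Call a point \emph{genuine} if it is outside $D$ and its computed label is not $\bot$. We show that almost surely there is no genuine point.

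\textbf{The genuine points fit together.} A genuine point $p$ has at least four directions $k$ such that its label is supported at $p[k]$ and $P_k(p)$ avoids $D$. All the labels inspected in such a direction belong to genuine points.

Let $p,p'$ be genuine points with the same coordinates $(b,q,c,g)$. We claim that they have the same label. Replacing the later one repeatedly by a genuine parent $p[k]$, we may assume that they have the same time. Since $4+4>7$, they have one of the above directions in common. In this direction we find genuine parents with the same respective labels, the same $(b,q,c,g)$, and strictly closer coordinates $u$. After finitely many steps the two points coincide, which proves the claim.

Let $\Lambda$ be the set of $x=(q,c,g)$ which occur in genuine points. By the claim and the definition of support, for each $x\in\Lambda$ the genuine labels fill the whole plane $b$ with a configuration of $\Theta$. So $x$ has an address $\alpha(x)$ and a flag, which are admissible. If this flag requires $\zeta$, then $x+\zeta\in\Lambda$ and $\alpha(x+\zeta)=\alpha(x)+\zeta$.

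\textbf{No address has finite depth.} Fix a point $p$, an index $i$ and a rational $s_*>s_i(\epsilon)$. Consider a level $m$ which uses $Z^i$, and a point $o$ within distance $\kappa_m^2$ of $p$. Let $\E$ be generated by the trajectory up to the beginning of the program of $o$ and by all the noise which is not private to $o$. By~\eqref{eq:oneway}, Lemma~\ref{lem:correlation} applies, and Hoeffding's inequality gives
\[
P\left(T(o)\geq Hs_*^m\right)\leq\exp\left(-H(s_*^m-s_i(\epsilon)^m)^2/2\right)\leq\exp\left(-2^{m^2/2}\right)
\]
for large $m$. By~\eqref{eq:refresh}, the same bound holds for the probability that $o$ is not refreshed. By~\eqref{eq:witness}, it holds for the probability that the run contains a path of $n/2$ points of $D$. There are only $2^{O(m^3)}$ points $o$. By the Borel--Cantelli lemma, almost surely, for all $p,i,s_*$, none of these events occurs for large $m$.

Suppose that $p$ is genuine, and that its address has finite depth $\kappa$ and parameter $\theta$. Then $\theta\in K_\kappa$, so $\theta\neq\epsilon$. By~\eqref{eq:separate}, we can choose $i$ and $s_*$ with $s_i(\epsilon)<s_*<s_i(\theta)$. Let $m$ be a large level which uses $Z^i$. Following required moves through genuine parents, we first bring $\mathbf c$ to $0$ modulo $5^{l(\kappa_m)}$, along the boundaries of the squares of the carpet. We then increase the depth to $\kappa_m-1$ and bring $\mathbf g$ to $0$ modulo $5^{m^3}$. This takes $O(\kappa_m)$ steps and ends at a genuine check. It has a parent $o\notin D$ with $W(o)=1$, whose address is that of an output point of level $m$.

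All the moves of $g$ are required, so the genuine points of the run of $o$ bear the instructions of the program. Lemma~\ref{lem:answer} gives $T(o)\geq Hs_i(\theta_m)^m/m\geq Hs_*^m$ for large $m$. This is a contradiction.

\textbf{Infinite depth is invisible.} Fix $q$, $g$ and $l\geq1$, and consider the elements of $\Lambda$ in the corresponding plane $c$. To each of them attach the square of side $5^l$ in which its position is $\mathbf c$ modulo $5^l$. By (A1), the whole pattern of order $l$ in this square belongs to $\Lambda$ and is attached to the same square. Two overlapping squares of the same size have a common boundary point. So the attached squares are equal or disjoint, and $\Lambda$ meets each of them exactly in its pattern.

A diagonal segment of $5^l$ sites meets at most nine of these squares, so it contains at most $9\cdot4^l$ elements of $\Lambda$. A fixed cell of $F$ travels along a diagonal. By stationarity, it is genuine at a given time with probability at most $9(4/5)^l$. As $l$ is arbitrary, almost surely no point is genuine.

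\textbf{Conclusion.} The protected layers are now blank outside $D$. By Lemma~\ref{lem:witness} and~\eqref{eq:witness}, the paths of $D$ starting at any given point have bounded length. Since $\epsilon>0$, the unprotected layers are functions of the noise. Applying the rule finitely many times, we obtain the protected layers in $D$, and then the content of every track. So in every copy the trajectory is almost surely a function of the noise, and this function does not depend on the invariant measure.
\end{proof}

\subsection{Non-uniqueness outside $G$}

Fix a cell of $F$. Let $\mathsf A_L(t)$ be the event that, at time $t$, this cell starts a path of $L$ points whose labels are not $\bot$. Its probability depends continuously on the law of the configuration at time $t-L$. If all labels are initially $\bot$, then by induction the other labels only appear in $\cl N$, where $N$ is the set of fakes. Taking Ces\`aro means and using~\eqref{eq:witness}, we find an invariant measure $\pi_\epsilon$ such that
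\begin{equation}\label{eq:blank}
P_{\pi_\epsilon}(\mathsf A_L(t))\leq2\gamma^L\qquad\text{for all }t\geq L .
\end{equation}

\begin{prop}\label{prop:several}
If $\epsilon\notin G$, then $F_\epsilon$ has several invariant measures.
\end{prop}

\begin{proof}
If $\epsilon=0$, the layer $Z^1$ is a shift, with several fixed points. Assume $\epsilon>0$, so that $\epsilon\leq1-\eta$. Choose $q_0$ such that $\epsilon\in K_{q_0}$. We take it large enough that the estimates stated below for large $m$ hold whenever $\kappa_m\geq q_0$.

\textbf{The initial configuration.} Let $\theta$ be a binary expansion of $\epsilon$. To each $x=(q,c,g)$ with $q\geq q_0$ and $c\in C_{l(q)}$, give the address $(\theta,q,c,g)$ and its admissible flag. Fix one code in $\Omega_0$ for each address, and fill the plane $b$ above $x$ with a configuration of $\Theta$ using these codes, independently of $u$. Put $\bot$ elsewhere. We call this the \emph{reference}.

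For $t\leq0$, freeze the labels at the reference and let the other layers evolve with their noise. This is well defined, because the programs have finite duration and the lines of $Z^i$ are reset infinitely often. From time $0$ on, apply $F_\epsilon$. An \emph{error} is a point where the reference is not $\bot$ and where the label, before or after the noise, differs from it.

The \emph{zone} of an output point $o$ of level $m$ is the set of points with $q\geq\kappa_m$ whose coordinates $(q,g)$ are within $4^{m^3}$ of those of $o$. Two zones are equal or disjoint, and no zone contains a check of the reference. Let $N_o$ be the set of faults in the zone of $o$. Witnesses and goodness for the run of $o$ refer to $N_o$.

\textbf{Three families of balls.} The first family consists of the faults, seen as balls of radius $0$. It satisfies the hypothesis of Lemma~\ref{lem:balls}.

The second consists of the balls of center $o$ and radius $10^6L$, with $L\geq m^4$, such that a witness of size $L$ meets the run of $o$, or $L=m^4$ and (G3) fails. By~\eqref{eq:delta}, a seed is calm with probability at least $0.99$. For large $m$, these events are independent for seeds at mutual distance at least $m^5$. So the probability $\beta_l$ that a gadget $\mathsf G_l$ is unsound satisfies $\beta_0\leq0.01$ and $\beta_{l+1}\leq15\beta_l^2$. With Hoeffding's inequality for the first seeds, (G3) fails with probability at most $2H(0.15)^{2^m}+\exp(-H/3)$. A witness of size $L$ meets the run with probability at most $(2r+1)^{22}\gamma^L$. Hence, for large $m$, the ball belongs to the family with probability at most
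\[
\gamma^{L/2}\leq\delta_0^{10^6L+1}.
\]
This event depends only on the faults of the zone whose coordinates $(u,b,c,w+t)$ are within $10^6L$ of those of $o$. Output points of the same zone have the same $(q,g)$. So disjoint balls give independent events, and the hypothesis of Lemma~\ref{lem:balls} holds.

The third family consists of the output points $o$ whose run is good, but which are not refreshed or satisfy $T(o)<Hs(\theta_m)^m/m$. Let $\E_m$ be generated by all the noise except the private noise of the output points of level at most $m$. By~\eqref{eq:oneway}, it determines the labels at $q=\kappa_m$, the goodness of the runs of level $m$, and the members of the family of higher level. Given $\E_m$, the output points of level $m$ belong to the family independently, since their private noises are disjoint. For a good run, Lemmas~\ref{lem:correlation} and~\ref{lem:good} show that the conditional mean of $T(o)$ is at least $H\epsilon s(\epsilon)^m/3$. Since $|\theta_m-\epsilon|\leq2^{-m}$ and $s(\epsilon)>0$, this is at least twice the threshold in~\eqref{eq:threshold} for large $m$. By Hoeffding's inequality and~\eqref{eq:refresh}, the conditional probability that $o$ belongs to the family is then at most $\delta_0$. Conditioning level by level gives the hypothesis of Lemma~\ref{lem:balls}.

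Let $N$ be the union of all these balls and $D=\cl N$. Then $P(p\in D)\leq\frac12$ for every $p$.

\textbf{Errors stay in $D$.} We show by induction on time that $D$ contains the errors and the output points where $W\neq1$. At each time we treat the errors first. There are no errors at times $t\leq0$, so the argument for output points applies directly to these times.

At an error $p$ which is not a fault, the reference label is unsupported in at least three directions $k$. In each of them, $P_k(p)$ contains an error or an output point with $W\neq1$. So $p\in D$.

Let $o$ be an output point of level $m$, and $D_o=\bigcap_\xi\cl{N_o}_\xi$. Suppose first that the run contains an error $p\notin D_o$. Any error $p'\notin D_o$ in the zone has three directions $k$ with an error at the time of $p'[k]$ and within distance $1$ of it. At most one of the sets $P_k(p')$ meets $D_o$, so two of these errors are again outside $D_o$. Starting from $p$, this can be repeated $4^{m^3}-r$ times without leaving the zone, and all the errors met are in $D$. By Lemma~\ref{lem:discs}(1), $D$ contains the disc of radius $4^{m^3}-r$ around $p$. This radius exceeds $(R+1)r$, so Lemma~\ref{lem:discs}(2) gives $o\in D$.

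Otherwise (G1) holds. If $o\notin D$, then $o$ is not the center of a ball of the second family, so its run is good. Moreover, $o$ is neither in the third family nor in $\cl{N_o}$. Lemmas~\ref{lem:good} and~\ref{lem:answer}, the latter applied to $\cl{N_o}$, give $W(o)=1$. This completes the induction.

\textbf{Conclusion.} A point $p\notin D$ has a parent $p[k]\notin D$ with the same reference label. If this label is not $\bot$, then $p$ starts arbitrarily long paths of labels different from $\bot$. Take the cell of $F$ which is at $q=q_0$, $c=0$ at time $0$. At all times $t\geq L$ which are multiples of $5^{l(q_0)}$, we get $P(\mathsf A_L(t))\geq\frac12$. Ces\`aro means give an invariant measure under which $\mathsf A_L$ has probability at least $5^{-l(q_0)}/2$ for all $L$. By~\eqref{eq:blank}, it differs from $\pi_\epsilon$.
\end{proof}

\section{Uniqueness versus ergodicity}\label{sec:consequences}

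Propositions~\ref{prop:unique} and~\ref{prop:several} give $\uni(F)=G$. With Proposition~\ref{prop:constraints}, the next statement completes the proof of the Main Theorem.

\begin{prop}
For $\epsilon\leq1-\eta$, the process $F_\epsilon$ is not ergodic.
\end{prop}

\begin{proof}
Build a reference as above on the sites with $c\in\N^2\cap\bigcap_lC_l$. Use the addresses $(\theta,\infty,c,g)$ for a fixed $\theta$, the idle instruction and no check, and require the moves of $c$ which stay in this set. These pairs are admissible. Start from this reference. Since it has no check, the errors stay in $\cl N$, where $N$ is the set of faults. A given point belongs to $\cl N$ with probability at most $\frac12$.

The cell which starts at $c=0$ is on the carpet at all the times $4\cdot5^l$. So $\limsup_tP(\mathsf A_L(t))\geq\frac12$ for every $L$. By~\eqref{eq:blank}, the law of the process does not converge to the invariant measure $\pi_\epsilon$.
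\end{proof}

Taking $G=\,]0,1]$ gives the following.

\begin{cor}
For every $\epsilon_0<1$, there is a cellular automaton $F$ on $\Z^{22}$ such that $F_\epsilon$ has a unique invariant measure for all $\epsilon>0$ and is not ergodic for any $\epsilon\leq\epsilon_0$.
\end{cor}

The phase diagram can also be dense with dense complement in an interval. For instance, there is a cellular automaton which has several invariant measures exactly when $\epsilon$ is a rational number of $[0,\frac12]$. Finally, we obtain the analogue with noise of a theorem of T\"orm\"a on deterministic automata~\cite{Tor15}.

\begin{cor}
Fix a rational $\epsilon\in\,]0,1[$. Given a cellular automaton $F$ on $\Z^{22}$, deciding whether $F_\epsilon$ has a unique invariant measure is $\Pi^0_2$-complete.
\end{cor}

\begin{proof}
The problem is $\Pi_2^0$ by Proposition~\ref{prop:constraints}. Given a Turing machine, let $O_k=\,]0,1]$ if it halts on input $k$, and $O_k=\,]\epsilon,1]$ otherwise. These sets are uniformly effectively open, and $\epsilon\in\bigcap_kO_k$ if and only if the machine halts on every input. The construction of Section~\ref{sec:realization}, with $\eta=(1-\epsilon)/2$, is algorithmic.
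\end{proof}

\section{Some remaining questions}

The theorem says nothing about dimensions below $22$. We have not tried to optimize this number, but the votes use additional dimensions in an essential way. Dimension one would presumably require the methods of~\cite{Gacs01}.

Our automata always have several invariant measures at $\epsilon=0$, because of the layer $Z^1$. We do not know whether every effective $G_\delta$ set containing $0$ and a neighborhood of $1$ is of the form $\uni(F)$. We also leave open the description of the sets of rates at which a perturbed cellular automaton is ergodic. By Section~\ref{sec:consequences}, this set can differ from $\uni(F)$.

\end{document}
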